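\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\Sch{{\mathbb S}}
\def\A{\mathcal{A}}
\def\E{\mathscr{E}}
\def\L{\mathscr{L}}
\def\D{\mathscr{D}}
\def\NN{\mathscr{N}}
\def\RR{\mathscr{R}}
\def\OO{\mathscr{O}}
\def\e{\mathbf{e}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
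\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\mass}{mass}

\begin{document}

\title[Holomorphic tensors on $\A_g$]{Holomorphic tensors on the moduli space of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective model of the moduli space $\A_g$ of principally polarized abelian varieties, without level structure.
We prove that the cotangent bundle of $X$ is big if $g$ is sufficiently large.
More generally, all of its non-trivial Schur powers are big.
For the top exterior power this is Tai's theorem that $\A_g$ is of general type.
Unlike pluricanonical forms, general tensors are obstructed by canonical singularities.
We overcome this by constructing a cusp form that vanishes to high order along every local monodromy.
The number of conditions is estimated by Hirzebruch--Mumford proportionality and the mass formula for Hermitian lattices.
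\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{section:introduction}
The spaces of holomorphic covariant tensors on a smooth projective variety are birational invariants.
For the moduli space $\A_g$ of principally polarized complex abelian varieties, of dimension $N=g(g+1)/2$, three kinds of tensors are classical.
Pluricanonical forms abound when $g\geq 7$, by Tai \cite{Tai}, Freitag \cite{Freitag} and Mumford \cite{Mumford2}.
Sections of the powers of $\Omega^{N-1}$ were constructed by Freitag \cite{Freitag2}, Weissauer \cite{Weissauer2} and Tsuyumine \cite{Tsuyumine} in order to study divisors on $\A_g$.
Alternating forms are rare: by Weissauer \cite{Weissauer1}, there are none in degree $0<p<g$.

This paper treats the remaining types of tensors, and in particular symmetric differentials.
These are known to exist if one adds a level structure and allows logarithmic poles \cite{Brunebarbe1}.
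Strong hyperbolicity properties of the compactifications are known when the level is large compared with $g$ \cite{Brunebarbe2,Cadorel}.
At level one, we know of no earlier construction of a non-zero holomorphic symmetric differential of positive degree, for any $g$.
We show that for large $g$, tensors of every type exist in the largest possible order of magnitude.

\subsection{Tensors on the Siegel modular variety}
Let $\HH_g$ be the Siegel upper half space and $\Gamma=\Sp_{2g}(\Z)$, so that $\A_g=\Gamma\backslash\HH_g$.
Throughout, $X$ is a smooth projective variety birational to $\A_g$.
A modular form $F$ of weight $2j$ gives a $\Gamma$-invariant symmetric differential
\[F(\tau)\det(d\tau)^j\]
of degree $gj$, which in general has poles on $X$.
The \emph{cusp obstructions} to its regularity come from the unipotent part of the monodromy around a divisor of $X$.
The \emph{elliptic obstructions} come from the semisimple part.

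For pluricanonical forms, the elliptic obstructions are removed by the Reid--Tai criterion.
There is no such criterion for symmetric differentials, which are already obstructed by a node on a surface.
For surfaces one can count the conditions imposed by the singular points \cite{BO,RR}.
On $\A_g$, the singular strata have large dimension, their number is super-exponential in $g$, and the orders of the monodromies are not bounded by any polynomial in $g$.

\subsection{Main results}
Let $\lambda=(\lambda_1\geq\dots\geq\lambda_N\geq0)$ be a non-zero partition, and let $\Sch_\lambda$ be the Schur functor.
On a suitable bundle $\mathrm{Fl}_\lambda\to X$ of partial flags there is a relatively ample line bundle $\OO(\lambda)$ such that
\[H^0(\mathrm{Fl}_\lambda,\OO(\lambda)^{\otimes m})=H^0(X,\Sch_{m\lambda}\Omega_X).\]
We call $\Sch_\lambda\Omega_X$ \emph{big} if $\OO(\lambda)$ is big, that is, if the dimensions of these spaces grow like $m^{\dim \mathrm{Fl}_\lambda}$.

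\begin{thm}[Theorem \ref{thm:conclusion}]
\label{mainthm:big}
There is a constant $g_0$ such that $\Sch_\lambda\Omega_X$ is big for every $g\geq g_0$ and every non-zero partition $\lambda$ with at most $N$ parts.
\end{thm}

The partition $(1,\dots,1)$ corresponds to the canonical bundle.
The partition $(1)$ gives the following.

\begin{cor}[Corollary \ref{cor:symmetric}]
\label{maincor:symmetric}
Let $g\geq g_0$.
Then the cotangent bundle of $X$ is big:
\[\liminf_{m\to\infty}\frac{h^0(X,\Sym^m\Omega_X)}{m^{2N-1}}>0.\]
The same holds for the quotient of $\HH_g$ by any subgroup of finite index in $\Gamma$.
\end{cor}

\begin{rem}
\begin{enumerate}
\item By \cite{BKT}, a linear representation of the fundamental group with infinite image forces the existence of symmetric differentials.
This does not apply to $X$.
Indeed, $\Gamma$ is generated by transvections, which are local monodromies, so $X$ is simply connected.
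\item The proof is effective, but we have not computed $g_0$, and the value that it gives would be very large.
We do not determine the first genus in which a symmetric differential exists.
\end{enumerate}
\end{rem}

\subsection{Technical tools}
\label{subsection:tools}
Call $\gamma\in\Gamma$ \emph{admissible} if $(\gamma^r-1)^2=0$ for some $r\geq1$ and the multiplicity of the eigenvalue $1$ is at least that of $-1$.
Up to sign, every local monodromy is admissible.
For $1\leq a\leq g$, let $\Sigma_a$ be the set of semisimple parts $\sigma$ of admissible elements such that $\sigma-1$ has rank $2a$.
These are elements of finite order in $\Sp_{2g}(\Q)$, and they need not lie in $\Gamma$.
Each of them defines a weighted order of vanishing $\ord_\sigma$ along its fixed locus $\D_\sigma\subset\HH_g$; see Definition \ref{def:order}.

Let $F=\sum_Tf(T)\e(\tr T\tau)$ be a cusp form of weight $k$, where $\e(z)=\exp(2\pi\sqrt{-1}z)$.
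Write $T^{(h)}$ for the upper left $h\times h$ block of $T$.
We consider two conditions:
\begin{itemize}
\item[(A)] (Cusp condition) If $f(T)\neq0$, then $\det T^{(h)}\geq(g^{1/4}k)^h$ for all $1\leq h\leq g$.
\item[(B)] (Elliptic condition) $\ord_\sigma(F)\geq300ak$ for all $1\leq a\leq g$ and all $\sigma\in\Sigma_a$.
\end{itemize}

\begin{thm}[Theorem \ref{thm:form}]
\label{mainthm:form}
If $g$ is sufficiently large, there is a non-zero cusp form for $\Gamma$ satisfying $\mathrm{(A)}$ and $\mathrm{(B)}$.
\end{thm}

We count the conditions in (A) by Fourier--Jacobi expansions, as Tai \cite{Tai} did for $h=1$.
We count those in (B) by taking successive Taylor coefficients along $\D_\sigma$ and comparing volumes.
For mirrors of reflections, this method is due to Gritsenko--Hulek--Sankaran \cite{GHS} and Ma \cite{Ma} in the orthogonal case.
Maeda \cite{Maeda} combined it with Prasad's volume formula in the unitary case.
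Here we need it in arbitrary codimension, and with weights that can be extremely small.
The loss caused by small weights is controlled by the integrality of the Weyl discriminant of $\sigma$.

\subsection{Outline of the proof of Theorem \ref{mainthm:big}}
An $\SL_g$-invariant tensor on $\Sym^2\C^g$ converts modular forms of a suitable weight $\kappa$ into rational tensors on $X$.
Consider a divisor whose monodromy has semisimple part in $\Sigma_a$ and nilpotent part of rank $h$.
The pole order along it is at most $(a+h)\kappa$, and (A) and (B) cancel this pole.
Condition (A) removes only a small proportion of the cusp forms.
The proportion removed by (B) for one conjugacy class in $\Sigma_a$ is at most $(C/g)^{ag/16}$ times the ratio of the volume of the fixed locus to that of $\A_g$.
The mass formula bounds the sum of these ratios by $g^{o(ag)}$, and Theorem \ref{mainthm:form} follows.

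\subsection{Organization of the paper}
Section \ref{section:dimension} contains two dimension estimates.
Section \ref{section:monodromy} describes admissible elements and their fixed loci, and Section \ref{section:criterion} proves the extension criterion.
The two obstructions are estimated in Sections \ref{section:cusp} and \ref{section:elliptic}.
Section \ref{section:volume} bounds the volumes of the fixed loci, and Section \ref{section:conclusion} completes the proofs.

\section{Dimension formula}
\label{section:dimension}
Let $\Lambda=\Z^{2g}$ with its standard symplectic form $\langle\ ,\ \rangle$, and let $V=\Lambda\otimes\Q$.
We embed $\HH_g$ in the Lagrangian Grassmannian of $V_\C$ by sending $\tau$ to the span of the columns of $\binom{\tau}{1}$.
These columns form the \emph{standard frame} of the tautological bundle $\E$.
We identify $\Sym^2\E$ with the cotangent bundle $\Omega$ by $ee'\mapsto\langle de,e'\rangle$.
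Modular forms of weight $k$ are invariant sections of $\L^k$, where $\L=\det\E$.
We write $M_k$ and $S_k$ for the spaces of modular forms and of cusp forms for $\Gamma$.

Let $\omega$ be the invariant Chern form of $\L$.
For an arithmetic quotient of an $n$-dimensional symmetric subdomain of $\HH_g$, we denote by $\vol$ the integral of $\omega^n/n!$ over it.
A point has volume $1$.
Put $N_j=j(j+1)/2$.

The letter $C$ denotes absolute constants, which may change from line to line.
In asymptotic statements about $k$, the genus is fixed and $k$ tends to infinity through sufficiently divisible integers.

By Siegel's volume formula and the proportionality principle \cite{Mumford}, \cite[Section 2]{Tai}, we have
\begin{equation}
\label{eq:dimension}
\dim S_k=(v_g+o(1))k^N,\qquad v_g=\vol(\A_g)=2\prod_{i=1}^g\frac{2^{i-1}(i-1)!\,\zeta(2i)}{(2\pi)^{2i}}.
\end{equation}
We set $v_0=2$.
Since $(i-1)!\geq g^{i-1}\exp(-g)\geq g^i\exp(-2g)$, we obtain
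\begin{equation}
\label{eq:ratio}
v_{g-j}\leq C^{jg}g^{-(N-N_{g-j})}v_g\qquad(1\leq j\leq g).
\end{equation}

We also need an upper bound that is uniform in a representation.

\begin{lem}
\label{lem:uniform}
For each $j\geq1$ there is an integer $k_0$ with the following property.
Let $\rho$ be a representation of $\Sp_{2j}(\Z)$ with finite image, and let $k$ be a positive multiple of $k_0$.
Then the space of $\rho$-valued modular forms of weight $k$ has dimension at most
\[\dim\rho\cdot v_j\,(k+k_0N_j)^{N_j}.\]
\end{lem}
\begin{proof}
Choose $N_j+1$ forms of a sufficiently divisible weight $k_0$ with no common zero on the Satake compactification of $\A_j$.
They define a finite map to $\P^{N_j}$ of degree $D=N_j!\,v_jk_0^{N_j}$.
Let $Z$ be the Satake compactification for $\ker\rho$, let $\pi\colon Z\to\P^{N_j}$ be the induced finite map, and let $x\in\P^{N_j}$ be a general point.
Write $k=k_0l$.

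The components of a $\rho$-valued form $f$ are sections of $\pi^*\OO(l)$.
Suppose that $f$ vanishes to order greater than $l$ at every point of $\pi^{-1}(x)$.
By degree, it then vanishes on each component of the preimage of each line through $x$, so $f=0$.
The fibre $\pi^{-1}(x)$ consists of $D$ orbits of $\Sp_{2j}(\Z)$, and by equivariance it is enough to impose the vanishing at one point of each orbit.
Hence the dimension is at most $\dim\rho\cdot D\binom{l+N_j}{N_j}$, which implies the claim.
\end{proof}

\section{Local monodromy}
\label{section:monodromy}
Let $\gamma$ be admissible.
Its Jordan decomposition is $\gamma=\sigma(1+\nu)$, where $\sigma\in\Sp(V)$ has finite order, $\nu^2=0$ and $\sigma\nu=\nu\sigma$.
Let $\Phi_n$ be the $n$-th cyclotomic polynomial, and put
\[V_n=\ker\Phi_n(\sigma),\qquad \Lambda_n=\Lambda\cap V_n,\qquad d_n=\dim_\Q V_n=m_n\varphi(n).\]
Then $V$ is the orthogonal sum of the $V_n$.
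Sums and products over $n$ run over the $n$ with $V_n\neq0$; these satisfy $n\leq2\varphi(n)^2\leq8g^2$.
We write
\[2a=\sum_{n\geq2}d_n,\qquad b=g-a,\qquad h=\operatorname{rank}\nu.\]
Note that
\begin{equation}
\label{eq:nu}
n\nu=\gamma^n-1\quad\text{on }V_n.
\end{equation}

\begin{lem}
\label{lem:index}
Let $I=[\Lambda:\bigoplus_n\Lambda_n]$ and $\eta(n)=\prod_{p\mid n}p^{1/(p-1)}$.
\begin{enumerate}
\item We have $I\leq\prod_n\eta(n)^{2d_n}$.
In particular, $I\leq I_0:=\max_{n\leq 8g^2}\eta(n)^{4a}$, and $I_0=g^{o(a)}$ as $g\to\infty$, uniformly in $a$.
\item If $g\geq8$, there is a sublattice $\Lambda'\subset\Lambda$ of index at most $g^{18a}$ with $\nu\Lambda'\subset\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $n$ be the largest index that occurs, and let $\Lambda_{<n}=\Lambda\cap V_n^\perp$.
The quotient $\Lambda/(\Lambda_n\oplus\Lambda_{<n})$ is isomorphic to $\mathrm{pr}(\Lambda)/\Lambda_n$, where $\mathrm{pr}$ is the projection to $V_n$.
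Put $P=\prod_{j=1}^{n-1}\Phi_j^2$.
Since $P(\gamma)$ kills $V_n^\perp$, it maps $\mathrm{pr}(\Lambda)$ into $\Lambda_n$.
So the order of the quotient is at most $|\det(P(\gamma)|V_n)|$.

Let $\zeta_n=\e(1/n)$.
For $j<n$, the number $\Phi_j(\zeta_n)$ is a unit unless $j\mid n$.
The product of the $\Phi_j(\zeta_n)$ over the proper divisors $j$ of $n$ is $n\zeta_n^{-1}/\Phi_n'(\zeta_n)$.
By the formula for the cyclotomic discriminant, it has absolute norm $\eta(n)^{\varphi(n)}$.
Hence $|\det(P(\gamma)|V_n)|=\eta(n)^{2d_n}$, and we continue by induction with $\Lambda_{<n}$.
Finally, $\eta(n)$ is at most the number of divisors of $n$, which is $n^{o(1)}$.

(2) By (\ref{eq:nu}) we can take $\Lambda'=\bigoplus_n n\Lambda_n$.
As $\eta(n)\leq n$, its index is at most $\prod_nn^{3d_n}\leq(8g^2)^{6a}$.
\end{proof}

Now let $a\geq1$.
The centralizer $H$ of $\sigma$ in $\Sp(V)$ is the product of $\Sp(V_1)$, of $\Sp(V_2)$, and of a unitary group of rank $m_n$ for $\Q(\zeta_n)$ for each $n\geq3$.
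The fixed locus $\D_\sigma$ is the symmetric domain of $H(\R)$.
We put $\Gamma_\sigma=\Gamma\cap H(\Q)$ and denote the codimension of $\D_\sigma$ by $c$.

\begin{lem}
\label{lem:codimension}
We have $c\geq ag/16$.
\end{lem}
\begin{proof}
Write $a=a'+a''$ with $2a'=d_2$.
The unitary factors contribute at most $\sum_{n\geq3}\varphi(n)m_n^2/8\leq a''^2/4$ to the dimension of $\D_\sigma$.
Therefore
\[c\geq N-N_b-N_{a'}-a''^2/4\geq ab+a''^2/4.\]
If $b\geq g/4$, we are done.
Otherwise $a'\leq b<g/4$ by admissibility, so $a''>g/2$ and $c\geq g^2/16$.
\end{proof}

Near a point of $\D_\sigma$, choose holomorphic coordinates $(y,x_1,\dots,x_c)$ such that $y$ is $\sigma$-invariant and $x_i\circ\sigma=\e(\theta_i)x_i$ with $0<\theta_i<1$.
We give a monomial $\prod x_i^{\alpha_i}$ the \emph{weight} $\sum\alpha_i\theta_i$ and the \emph{degree} $\sum\alpha_i$.

\begin{defn}
\label{def:order}
We write $\ord_\sigma(F)\geq t$ if, at every point of $\D_\sigma$, the expansion of $F$ in the $x_i$ contains only monomials of weight at least $t$.
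\end{defn}

A function with eigenvalue $\e(\theta)$, where $0<\theta<1$, contains only monomials of weight at least $\theta$.
So the definition does not depend on the coordinates.
Let $\NN_\theta$ be the summand of the conormal bundle spanned by the $dx_i$ with $\theta_i=\theta$, and let $c_\theta$ be its rank.
For $s=(s_\theta)$ put
\[\Sym^s\NN=\bigotimes_\theta\Sym^{s_\theta}\NN_\theta,\qquad \|s\|=\sum_\theta\theta s_\theta.\]
Order the monomials first by weight and then by degree.
A change of coordinates acts on a monomial through its linear part, up to later monomials.
Thus the first non-zero part of the expansion of a section of $\L^k$ is a well-defined section over $\D_\sigma$ of a direct sum of bundles $\L^k\otimes\Sym^s\NN$.

\section{Extension criterion}
\label{section:criterion}
A $\GL_g$-homomorphism $\det^\kappa\to(\Sym^2\C^g)^{\otimes M}$ induces an equivariant map $\iota\colon\L^\kappa\to\Omega^{\otimes M}$ on $\HH_g$.
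It sends modular forms of weight $\kappa$ to rational tensors on $X$.

\begin{prop}
\label{prop:criterion}
Let $g\geq4^8$, and let $F\in S_k$ satisfy $\mathrm{(A)}$ and $\mathrm{(B)}$.
Suppose that $\kappa=2kl$ with $l$ a positive integer.
Then $\iota(F^lG)$ is holomorphic on $X$ for every $G\in M_{kl}$.
\end{prop}
\begin{proof}
It suffices to prove boundedness near a general point of each prime divisor of $X$.
Choose coordinates $(w,u)$ there such that the divisor is $\{w=0\}$ and its complement maps to the part of $\A_g$ over which $\Gamma/\{\pm1\}$ acts freely.

\emph{Step 1: the period map.}
Put $w=\e(z)$.
The map to $\A_g$ lifts to a map $\tau$ to $\HH_g$ with $\tau(z+1,u)=\gamma\tau(z,u)$.
By the monodromy theorem \cite{Schmid}, we may choose the sign of $\gamma$ so that it is admissible.
We use the notation of Section \ref{section:monodromy}, allowing $a=0$.
The image of $\nu$ is isotropic.
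So after conjugation in $\Gamma$, the transformation $\exp(z\nu)$ is the translation by $zB$, where $B=\operatorname{diag}(B_0,0)$ and $B_0$ is an invertible rational symmetric matrix of size $h$.

Let $r$ be the order of $\sigma$, and put $q=\e(z/r)$.
By the nilpotent orbit theorem \cite{Schmid}, $B_0$ is positive definite and
\[\tau(z,u)=zB+\psi(q,u),\qquad \psi(\zeta_rq,u)=\sigma\psi(q,u),\]
where the symmetric matrix $\psi$ is holomorphic across $q=0$.
Moreover, after shrinking the polydisc, there is a $y_0$ such that
\begin{equation}
\label{eq:positive}
\operatorname{Im}(zB+\psi(q,u))\geq(\operatorname{Im}z-y_0)B+\epsilon\cdot1_g\qquad(\operatorname{Im}z\geq y_0)
\end{equation}
for some $\epsilon>0$.
Here $z$ and $q$ may be taken as independent variables.
By absolute convergence of the Fourier series, every modular form is bounded on this region.

\emph{Step 2: the order of $F$.}
We claim that
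\begin{equation}
\label{eq:order}
F(\tau(z,u))=O(|w|^{2(a+h)k}).
\end{equation}
This is clear if $a=h=0$.

Suppose that $h<144a$.
For fixed $z$ and $u$, the map $\phi(q)=zB+\psi(q,u)$ takes values in $\HH_g$.
It satisfies $\phi(\zeta_rq)=\sigma\phi(q)$, because $\sigma$ commutes with $\nu$.
Hence $\phi(0)\in\D_\sigma$, and $x_i\circ\phi$ vanishes to order at least $r\theta_i$.
By (B), $F\circ\phi$ vanishes to order at least $300rak$.
It is bounded uniformly in $z$ and $u$, so the Schwarz lemma gives $F\circ\phi=O(|q|^{300rak})$ uniformly.
Setting $q=\e(z/r)$ proves (\ref{eq:order}), as $300a\geq2(a+h)$.

Suppose that $h\geq144a$ and $h>0$.
The matrix $B_0$ represents $\nu$ with respect to bases of $\Lambda/(\Lambda\cap\ker\nu)$ and $\Lambda\cap\operatorname{im}\nu$.
So Lemma \ref{lem:index} (2) gives $\det B_0\geq g^{-18a}\geq g^{-h/8}$.
If $f(T)\neq0$, then (A) and the inequality of arithmetic and geometric means give
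\[\tr(TB)\geq h(\det T^{(h)}\det B_0)^{1/h}\geq g^{1/8}hk\geq2(a+h)k.\]
Now (\ref{eq:order}) follows from (\ref{eq:positive}) and the Fourier expansion.

\emph{Step 3: the pole of $\iota$.}
The Lagrangian $\psi(0,u)$ is $\sigma$-stable, so it meets $V_{1,\C}$ in a space of dimension $b$.
Its intersection with $V_{1,\C}\cap\ker\nu$ thus has dimension at least $b-h$.
Near a general point these intersections form a holomorphic vector bundle.
Extend a frame of it to sections of $\psi^*\E$, and replace each section $e$ by $r^{-1}\sum_{j=1}^r\sigma^{-j}e(\zeta_r^jq,u)$.
Complete the result to a frame $e_1,\dots,e_g$ of $\psi^*\E$.
All but at most $a+h$ indices $i$ are then \emph{good}, in the sense that
\[e_i(\zeta_rq,u)=\sigma e_i(q,u),\qquad\nu e_i(0,u)=0.\]

The sections $\exp(z\nu)e_i$ form a frame of $\tau^*\E$.
It differs from the standard frame by an invertible holomorphic matrix in $(q,u)$.
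The products of its members correspond to the $1$-forms
\[\beta_{ij}=\langle de_i,e_j\rangle+\langle\nu e_i,e_j\rangle\,dz.\]
The coefficients of $\beta_{ij}$ with respect to $dw$ and $du$ are $O(|w|^{-1})$.
If $i$ and $j$ are both good, then $\langle de_i,e_j\rangle$ and $\langle\nu e_i,e_j\rangle$ are invariant under $q\mapsto\zeta_rq$.
So they are holomorphic in $(w,u)$, and the second vanishes on $w=0$.
In this case $\beta_{ij}$ is holomorphic in $(w,u)$.

The map $\iota$ sends the $\kappa$-th power of the determinant of our frame to a constant linear combination of tensor products of the $\beta_{ij}$.
By equivariance under the diagonal torus, each index occurs exactly $\kappa$ times in each product.
So at most $(a+h)\kappa$ factors have a pole.
On the other hand, $F^lG=O(|w|^{(a+h)\kappa})$ by (\ref{eq:order}).
Hence $\iota(F^lG)$ is bounded.
\end{proof}

\section{Cusp obstructions}
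\label{section:cusp}

\begin{prop}
\label{prop:cusp}
The forms satisfying $\mathrm{(A)}$ have codimension at most
\[\Bigl(v_g\sum_{h=1}^g(Cg^{-1/8})^{hg}+o(1)\Bigr)k^N\]
in $S_k$.
\end{prop}
\begin{proof}
Fix $h$, and put $j=g-h$ and $R=g^{1/4}k$.
It suffices to kill the Fourier--Jacobi coefficients whose index $T$ is a positive definite half-integral $h\times h$ matrix with $\det T\leq R^h$.
One index in each $\GL_h(\Z)$-class is enough.

By Minkowski \cite{Minkowski}, the number of classes of positive definite integral matrices of size $h$ and determinant at most $x$ is asymptotic to
\[\frac{2}{h+1}\prod_{i=2}^h\pi^{-i/2}\Gamma(i/2)\zeta(i)\cdot x^{(h+1)/2}\qquad(x\to\infty).\]
We apply this to $2T$.
For large $k$, there are at most $C^{h^2}g^{N_h/2}R^{N_h}$ indices to consider.

If $j=0$, each index gives one condition.
Let $j\geq1$.
The theta decomposition \cite[Section 3]{Ziegler} embeds the Jacobi forms of weight $k$ and index $T$ in the space of modular forms of degree $j$ and weight $k-h/2$ with values in a Weil representation.
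This representation has finite image and dimension $\det(2T)^j$.
We tensor with the $h$-th tensor power of the vector of the $2^j$ theta constants of second order, which has weight $1/2$.
This gives an embedding in the forms of weight $k$ for a representation of $\Sp_{2j}(\Z)$ with finite image and dimension at most $(4R)^{hj}$.
By Lemma \ref{lem:uniform}, each index gives at most $(4R)^{hj}(v_j+o(1))k^{N_j}$ conditions, uniformly in $T$.

Put $n_h=N_h+hj=N-N_j$, so that $n_h\geq N_h$ and $n_h\geq hg/2$.
By (\ref{eq:ratio}), the coefficient of $k^N$ in the number of conditions for this $h$ is at most
\[C^{hg}g^{N_h/2}g^{n_h/4}v_j\leq C^{hg}g^{-n_h/4}v_g\leq(Cg^{-1/8})^{hg}v_g.\qedhere\]
\end{proof}

\section{Elliptic obstructions}
\label{section:elliptic}
Fix $\sigma\in\Sigma_a$.
At a point of $\D_\sigma$, choose a unit vector in each $\NN_\theta$.
The curvature of $\NN_\theta$, evaluated on this vector, is a Hermitian form on the tangent space of $\D_\sigma$.
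We normalize it as a Chern form, and regard it as an endomorphism $A_\theta$ by means of $\omega$.

\begin{lem}
\label{lem:curvature}
For all real numbers $s_\theta\geq0$ we have
\[0<\det\Bigl(1+\sum_\theta s_\theta A_\theta\Bigr)\leq(2\pi)^{4ag}\exp\bigl((g+1)\|s\|\bigr)\prod_\theta\theta^{c_\theta}.\]
\end{lem}
\begin{proof}
Using a unitary frame of $\E$, we identify the tangent space of $\HH_g$ with the symmetric matrices.
Then $\sigma$ acts by $\xi\mapsto U\xi\,{}^tU$ for a unitary matrix $U$.
Up to a common positive factor, $\omega$ is the form $\tr(\xi^*\xi)$, and the curvature of $\Omega=\Sym^2\E$ on the covector dual to a matrix $v$ with $\tr(v^*v)=1$ is the form
\[\xi\longmapsto2\tr\bigl((\xi v^*)^*\,\xi v^*\bigr).\]
This form is semipositive.
Its trace is $g+1$, since $\sum\xi^*\xi=\frac{g+1}{2}\cdot1_g$ for an orthonormal basis of the symmetric matrices.
The bundles $\NN_\theta$ are orthogonal holomorphic summands of $\Omega|_{\D_\sigma}$.
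Hence $A_\theta\geq0$ and $\tr A_\theta\leq g+1$.

If $\xi$ is fixed by $\sigma$ and $v$ has eigenvalue $\e(\theta)$, then $U(\xi v^*)U^{-1}=\e(-\theta)\xi v^*$.
So the rank of $A_\theta$ is at most the multiplicity $r_\theta$ of $\e(-\theta)$ for $\Ad U$ on $\mathfrak{gl}_g(\C)$.
This is also the multiplicity of $\e(\theta)$.
For semipositive matrices we have $\det(1+A+A')\leq\det(1+A)\det(1+A')$.
Therefore
\[\det\Bigl(1+\sum_\theta s_\theta A_\theta\Bigr)\leq\prod_\theta\theta^{-r_\theta}\det(1+\theta s_\theta A_\theta)\leq\exp\bigl((g+1)\|s\|\bigr)\prod_\theta\theta^{-r_\theta}.\]

For $0<\theta<1$, let $\mu_\theta$ be the multiplicity of $\e(\theta)$ for $\Ad\sigma$ on $\mathfrak{sp}(V_\C)$.
The Cartan decomposition shows that $\mu_\theta\geq r_\theta+c_\theta$.
Also $\sum\mu_\theta\leq\dim\Sp_{2g}-\dim\Sp_{2b}\leq4ag$.
Since $\Ad\sigma$ is defined over $\Q$ and has finite order, $\prod(1-\e(\theta))^{\mu_\theta}$ is a non-zero integer.
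It follows that
\[\prod_\theta\theta^{r_\theta+c_\theta}\geq\prod_{0<\theta<1}\Bigl(\frac{|1-\e(\theta)|}{2\pi}\Bigr)^{\mu_\theta}\geq(2\pi)^{-4ag},\]
which completes the proof.
\end{proof}

\begin{prop}
\label{prop:elliptic}
If $g$ is sufficiently large, the forms with $\ord_\sigma(F)\geq300ak$ have codimension at most
\[\bigl((C/g)^{ag/16}\vol(\Gamma_\sigma\backslash\D_\sigma)+o(1)\bigr)k^N\]
in $S_k$.
\end{prop}
\begin{proof}
Put $t=300a$ and
\[\RR_k=\bigoplus_{\|s\|\leq tk}\L^k\otimes\Sym^s\NN.\]
We filter $S_k$ by the first non-zero part of the expansion along $\D_\sigma$, as at the end of Section \ref{section:monodromy}.
This part is $\Gamma_\sigma$-invariant.
A cusp form has bounded Petersson norm and $H(\R)$ is transitive on $\D_\sigma$, so Cauchy's estimates show that this part also has bounded norm.
Hence the codimension is at most the dimension of the space of bounded $\Gamma_\sigma$-invariant holomorphic sections of $\RR_k$.

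Let $\Gamma'$ be a neat normal subgroup of finite index in $\Gamma_\sigma$.
Let $Y$ be a smooth projective toroidal compactification of $\Gamma'\backslash\D_\sigma$ on which $Q=\Gamma_\sigma/\Gamma'$ acts.
We extend all bundles canonically to $Y$.
By \cite{Mumford}, bounded sections extend to $Y$, and Chern numbers are the integrals of the invariant Chern forms.
The bundle $\E$ is nef on $Y$ by \cite{Kawamata}.
So are $\L$, the summands $\NN_\theta$ of $\Sym^2\E$, and $\RR_k$.

The variety $P=\operatorname{Proj}_Y\bigoplus_k\RR_k$ has dimension $N$.
For divisible $k$, the line bundle $\OO_P(k)$ is nef and descends to $P/Q$.
The degree of $P\to P/Q$ is at least the degree $\delta$ of $Y\to Y/Q$.
Asymptotic Riemann--Roch on $P$ and on $P/Q$ gives
\[\dim H^0(Y,\RR_k)^Q\leq\delta^{-1}\chi(Y,\RR_k)+o(k^N).\]

Let $\Pi$ be the fibre product over $Y$ of the projective bundles $\P(\NN_\theta)$, with tautological classes $\xi_\theta$.
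The function $\chi(Y,\L^k\otimes\Sym^s\NN)$ is a polynomial in $(k,s)$ with leading part $(k\L+\sum s_\theta\xi_\theta)^{\dim\Pi}/(\dim\Pi)!$.
At each point, the Chern form of this class is the direct sum of the horizontal form given by $k+\sum s_\theta A_\theta$ and of $s_\theta$ times the Fubini--Study forms of the fibres.
By Lemma \ref{lem:curvature}, for $\|s\|\leq tk$ the leading part is at most
\[\delta\vol(\Gamma_\sigma\backslash\D_\sigma)\,k^{N-c}(2\pi)^{4ag}\exp((g+1)t)\prod_\theta\frac{\theta^{c_\theta}s_\theta^{c_\theta-1}}{(c_\theta-1)!}.\]
We sum over $s$, using
\[\int_{s\geq0,\ \|s\|\leq tk}\ \prod_\theta\frac{\theta^{c_\theta}s_\theta^{c_\theta-1}}{(c_\theta-1)!}\,ds=\frac{(tk)^c}{c!}.\]
The terms of lower degree contribute $O(k^{N-1})$.
Thus the codimension is at most
\[\Bigl(C^{ag}\frac{t^c}{c!}\vol(\Gamma_\sigma\backslash\D_\sigma)+o(1)\Bigr)k^N.\]
Finally, Lemma \ref{lem:codimension} gives $t^c/c!\leq(3t/c)^c\leq(C/g)^{ag/16}$ for large $g$.
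\end{proof}

\section{Volume estimation}
\label{section:volume}
Call a quantity \emph{small} if it is at most $g^{o(ag)}$ as $g\to\infty$, uniformly in $1\leq a\leq g$ and in all other data.
The quantities
\begin{equation}
\label{eq:small}
C^{ag},\qquad I_0^{Cg},\qquad\prod_nn^{Cm_nd_n}
\end{equation}
are small.
For the second this is Lemma \ref{lem:index}.
For the third, note that $n^{m_nd_n}=(n^{1/\varphi(n)})^{d_n^2}\leq3^{d_n^2}$ and $\sum_{n\geq2}d_n^2\leq4a^2$.
The aim of this section is the following estimate.

\begin{thm}
\label{thm:volume}
The set $\Sigma_a$ consists of finitely many $\Gamma$-conjugacy classes, and
\[\frac{1}{v_g}\sum_{[\sigma]\subset\Sigma_a}\vol(\Gamma_\sigma\backslash\D_\sigma)\]
is small.
\end{thm}

We first rewrite the sum.
Fix the isomorphism class of the rational symplectic space with automorphism $(V,\sigma)$.
Call a unimodular lattice in $V$ \emph{admissible} if it has an admissible automorphism with semisimple part $\sigma$.
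The conjugacy classes in $\Sigma_a$ of type $(V,\sigma)$ correspond to the $H(\Q)$-orbits of admissible lattices.

For any lattice $\Lambda\subset V$ with stabilizer $\Delta\subset H(\Q)$, let $\mass(\Lambda)$ be $\vol(\Delta\backslash\D_\sigma)$ divided by the order of the kernel of the action of $\Delta$ on $\D_\sigma$.
This number is multiplied by the index when $\Delta$ is replaced by a subgroup.
The kernel acts by $\pm1$ on $V_1$, and through a finite subgroup of $\GL_{2a}(\Z)$ on $V_1^\perp$.
By reduction modulo $3$, its order is at most $2\cdot3^{4a^2}$, which is small.
So it suffices to bound the sum of the masses.

\subsection{The mass formula}
For $n\geq3$, the space $V_n$ is a vector space over $K=\Q(\zeta_n)$ through $\sigma$.
Let $K^+$ be the real subfield of $K$, of degree $e=\varphi(n)/2$.
The different of $K/\Q$ divides $n$ and has the totally imaginary generator $\vartheta=\zeta_n^{1-e}\Phi_n'(\zeta_n)$.
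There is a unique Hermitian form $(\ ,\ )$ on $V_n$ with
\[\langle x,y\rangle=\operatorname{Tr}_{K/\Q}\bigl(\vartheta^{-1}(x,y)\bigr).\]
A $\Z[\zeta_n]$-lattice has the same dual for the two forms.

A $\Z[\zeta_n]$-lattice is \emph{maximal} if it is maximal among those on which all values $(x,x)$ are integral.
The maximal lattices form one genus.
On them, $(x,y)$ lies in the inverse different of $K/K^+$, so $n\langle\ ,\ \rangle$ is integral.

For an arithmetic group $\Delta$, let $\vol_{HM}(\Delta)$ be the absolute value of its rational Euler characteristic, divided by the Euler number of the compact dual of its symmetric domain.
For a finite group this is $1/|\Delta|$.

\begin{thm}[\cite{GHY,Gross,Prasad}]
\label{thm:mass}
Let $\chi$ be the quadratic character of $K/K^+$, and let $m=m_n$.
The sum of $\vol_{HM}(\mathrm{U}(M))$ over the classes of maximal lattices $M\subset V_n$ is
\[2^{1-em}\prod_{j=1}^m|L_{K^+}(1-j,\chi^j)|\prod_{\mathfrak p}\lambda_{\mathfrak p}.\]
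Here $\lambda_{\mathfrak p}\leq(\mathrm N\mathfrak p)^m$ for every prime $\mathfrak p$ of $K^+$.
If $\mathfrak p$ is unramified in $K$ and the determinant of $V_n$ is a norm at $\mathfrak p$, then $\lambda_{\mathfrak p}=1$.
\end{thm}

For definite forms this is Shimura's mass formula, with the local factors listed in \cite{GHY}.
The signature enters its adelic proof only through the archimedean measure.
By the computation of Euler--Poincar\'e measures in \cite{Gross}, the normalization $\vol_{HM}$ makes that factor independent of the signature.

Call a lattice $M=\bigoplus_nM_n\subset V$ \emph{standard} if $M_1\subset V_1$ and $M_2\subset V_2$ are unimodular and $M_n\subset V_n$ is maximal for $n\geq3$.

\begin{lem}
\label{lem:standard}
The number of types $(V,\sigma)$ that occur in $\Sigma_a$ is small.
For each of them, the sum of $\mass(M)/v_g$ over the $H(\Q)$-orbits of standard lattices is small.
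\end{lem}
\begin{proof}
Let $\Lambda$ be admissible and let $n\geq3$.
Let $\mathfrak f_n$ be the product of the primes of $K^+$ that divide $n$ or at which the determinant of $V_n$ is not a norm.
Away from $n$, the lattice $\Lambda_n$ is $\sigma$-stable by (\ref{eq:nu}), and it cannot be self-dual at a prime dividing $\mathfrak f_n$.
Its discriminant is at most $I_0^2$.
Therefore
\[\mathrm N\mathfrak f_n\leq J_n:=n^{e}I_0^2.\]

There are at most $(8a^2)^{2a}$ possibilities for $(d_n)$.
By Landherr's theorem, the Hermitian space $V_n$ is determined by its signatures and by the set of primes at which its determinant is not a norm.
There are at most $2^{d_n}$ choices of signatures.
There are at most $\zeta_{K^+}(2)J_n^2\leq2^eJ_n^2$ ideals of norm at most $J_n$.
The product of all these numbers is small by (\ref{eq:small}).
This proves the first assertion.

The total mass of the standard lattices is a product over $n$.
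The factor for $n=1$ is at most $v_b$.
The factor for $n=2$ is at most $v_{d_2/2}\leq g^{d_2^2/8}$, by (\ref{eq:dimension}).

Let $n\geq3$.
The compact dual is a product of Grassmannians, on each of which $\L^{-1}$ is the square of the Pl\"ucker bundle.
A Grassmannian of dimension $i$ has degree at most $i!$.
By proportionality, the factor for $n$ is thus at most $2^{d_n^2}$ times the sum in Theorem \ref{thm:mass}.
Each $L_{K^+}(1-j,\chi^j)$ is a product of $e$ Dirichlet $L$-values of conductor at most $n$.
The Bernoulli polynomials satisfy $|B_j(x)|\leq j!$ on $[0,1]$, so each of these values is at most $n^j(j-1)!$ in absolute value.
Since $m\leq g$ and $em^2/2\leq d_n^2/8$, the factor for $n$ is at most
\[2^{d_n^2}\,n^{m_nd_n}J_n^{m_n}\,g^{d_n^2/8}.\]

We have $\sum_nm_n\leq2g$ and $\sum_{n\geq2}d_n^2/8\leq a^2/2$.
So the total mass is at most a small multiple of $g^{a^2/2}v_b$.
As $N-N_b\geq a^2/2$, the second assertion follows from (\ref{eq:ratio}).
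\end{proof}

\subsection{Counting lattices}
Let $\Lambda$ be admissible, and put $P_n=\Z[\sigma]\Lambda_n$.
On $V_n$ we have $\sigma^i=\gamma^i(1-i\nu)$.
So (\ref{eq:nu}) gives
\[nP_n\subset\Lambda_n\subset P_n.\]
In particular, $nP_n$ is an integral lattice over $\Z[\zeta_n]$.
We say that $\Lambda$ is \emph{adjacent} to a standard lattice $M$ if $nP_n\subset M_n$ for all $n$.
This relation is $H(\Q)$-invariant, and every admissible lattice is adjacent to at least one standard lattice.

\begin{lem}
\label{lem:adjacent}
The number of admissible lattices adjacent to a given standard lattice is small.
\end{lem}
\begin{proof}
A $\Z[\zeta_n]$-lattice of rank $m$ has at most $3^{\varphi(n)}J^{m+1}$ submodules of index at most $J$.
Indeed, their generating Dirichlet series is $\prod_{i=0}^{m-1}\zeta_{\Q(\zeta_n)}(s-i)$, and we evaluate it at $s=m+1$ and use $\prod_{i\geq2}\zeta(i)<3$.
We recover $\Lambda$ from $M$ in three steps.

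First we choose $nP_n\subset M_n$.
The discriminant of $nP_n$ is at most $n^{2d_n}I_0^2$, and that of $M_n$ is at least $n^{-d_n}$.
So the index is at most $n^{2d_n}I_0$, and there are at most $3^{\varphi(n)}(n^{2d_n}I_0)^{2m_n}$ choices.

Next we choose $\Lambda_n/nP_n\subset P_n/nP_n$.
The automorphism $\gamma$ induces a $\Z[\zeta_n]$-linear endomorphism of $P_n/nP_n$, and there are $n^{m_nd_n}$ such endomorphisms.
The kernel and the image of $\Phi_n(\gamma)$ on $\Lambda_n$ are torsion-free modules over the Dedekind ring $\Z[x]/(\Phi_n)$, with ranks adding up to $m_n$.
Hence $\Lambda_n$ is generated over $\Z[\gamma]$ by at most $m_n+2\leq3m_n$ elements.
Choosing their images in $P_n/nP_n$, we get at most $n^{4m_nd_n}$ possibilities in this step.

Last we choose $\Lambda\supset\bigoplus_n\Lambda_n$ of index at most $I_0$.
By duality, there are at most $3I_0^{2g+1}$ choices.
The product of all these bounds is small by (\ref{eq:small}).
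\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Fix a type $(V,\sigma)$.
There are finitely many orbits of standard lattices.
By Lemma \ref{lem:adjacent}, there are therefore finitely many orbits of adjacent pairs $(\Lambda,M)$, and of admissible lattices.
Define the mass of a pair by means of its stabilizer.
Summing over the orbits of pairs in two ways gives
\[\sum_{[\Lambda]}\mass(\Lambda)\leq\sum_{[(\Lambda,M)]}\mass(\Lambda,M)=\sum_{[M]}\#\{\Lambda\text{ adjacent to }M\}\cdot\mass(M).\]
The theorem now follows from Lemmas \ref{lem:standard} and \ref{lem:adjacent}.
\end{proof}

\section{Conclusion}
\label{section:conclusion}
\subsection{Construction of the cusp form}

\begin{thm}
\label{thm:form}
If $g$ is sufficiently large, then for every sufficiently large and divisible $k$ there is a non-zero $F\in S_k$ satisfying $\mathrm{(A)}$ and $\mathrm{(B)}$.
\end{thm}
\begin{proof}
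It is enough to impose (B) for one $\sigma$ in each of the finitely many conjugacy classes.
By Propositions \ref{prop:cusp} and \ref{prop:elliptic} and Theorem \ref{thm:volume}, the forms satisfying (A) and (B) have codimension at most $(\varepsilon_gv_g+o(1))k^N$, where
\[\varepsilon_g=\sum_{h=1}^g(Cg^{-1/8})^{hg}+\sum_{a=1}^g(C/g)^{ag/16}g^{o(ag)}.\]
Since $\varepsilon_g\to0$ as $g\to\infty$, the theorem follows from (\ref{eq:dimension}).
\end{proof}

\subsection{Main results}

\begin{lem}
\label{lem:invariant}
Let $g\geq4$, and let $\lambda$ be a non-zero partition with at most $N$ parts.
For all sufficiently divisible $m$, the representation $\Sch_{m\lambda}(\Sym^2\C^g)$ has a non-zero $\SL_g$-invariant vector.
\end{lem}
\begin{proof}
These representations are spaces of sections of line bundles on the complete flag variety of $\Sym^2\C^g$.
A product of non-zero invariant sections is non-zero.
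So we may assume that $\lambda$ is a single column of length $p$.

The case $p=N$ is clear.
For $p=1$ and $p=N-1$, we use the determinant of a symmetric matrix.
For $2\leq p\leq N-2$, the Grassmannian has dimension at least $2(N-2)>g^2-1$.
By Rosenlicht's theorem it carries a non-constant $\SL_g$-invariant rational function.
The polar divisor of this function is defined by a section of a power of the Pl\"ucker bundle.
That section is invariant, because $\SL_g$ has no non-trivial character.
\end{proof}

\begin{thm}
\label{thm:conclusion}
If $g$ is sufficiently large, then $\Sch_\lambda\Omega_X$ is big for every non-zero partition $\lambda$ with at most $N$ parts.
\end{thm}
\begin{proof}
Let $F\in S_k$ be as in Theorem \ref{thm:form}.
By Lemma \ref{lem:invariant}, for sufficiently divisible $m$ there is an embedding
\[\iota\colon\L^\kappa\longrightarrow\Sch_{m\lambda}\Omega\subset\Omega^{\otimes m|\lambda|},\qquad\kappa=\frac{2m|\lambda|}{g}=2kl,\]
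with $l$ an integer.
We take $m$ so large that the ratios of the forms in $M_{kl}$ generate the function field of $\A_g$.
By Proposition \ref{prop:criterion}, the tensors $\iota(F^lG)$ with $G\in M_{kl}$ are holomorphic sections of $\Sch_{m\lambda}\Omega_X$.
They generate a subsheaf of rank one.
Its double dual is a line bundle $\mathscr B\subset\Sch_{m\lambda}\Omega_X$ whose sections define a birational map, so $\mathscr B$ is big.

Let $\pi\colon\mathrm{Fl}_\lambda\to X$ be the projection, and use additive notation.
The class $m\OO(\lambda)-\pi^*\mathscr B$ is effective.
Since $\OO(\lambda)$ is relatively ample and $\mathscr B$ is big, the class $\OO(\lambda)+j\pi^*\mathscr B$ is big for large $j$.
Hence
\[(jm+1)\OO(\lambda)=j\bigl(m\OO(\lambda)-\pi^*\mathscr B\bigr)+\bigl(\OO(\lambda)+j\pi^*\mathscr B\bigr)\]
is big.
\end{proof}

\begin{cor}
\label{cor:symmetric}
Let $g$ be sufficiently large.
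For every subgroup $\Gamma'\subset\Gamma$ of finite index, the smooth projective models of $\Gamma'\backslash\HH_g$ have big cotangent bundle.
\end{cor}
\begin{proof}
For $\Gamma'=\Gamma$, take $\lambda=(1)$ in Theorem \ref{thm:conclusion}; then $\mathrm{Fl}_\lambda=\P(\Omega_X)$ has dimension $2N-1$.
The general case follows, because holomorphic symmetric differentials pull back injectively under dominant rational maps of smooth projective varieties.
\end{proof}

\end{document}
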